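\documentclass[12pt]{amsart}
\usepackage{amssymb}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\G{\Gamma}
\def\At{\tilde{A}_2}
\def\PGL{{\rm PGL}}
\def\SL{{\rm SL}}
\def\Aut{\mathop{\rm Aut}\nolimits}
\def\covol{\mathop{\rm covol}\nolimits}
\def\e{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\begin{document}

\title{The density of lattices on triangle buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the covolume of a lattice on a building of type $\At$ from
below, in terms of the order of the building alone.  The building may
be exotic and the lattice need not be cocompact.  The bound holds
because some vertex stabilizer always acts faithfully on the ball of
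radius~$500$.  We also obtain a Hurwitz bound for finite triangle
complexes, and show that each order admits only finitely many
vertex-transitive lattices.
\end{abstract}

\maketitle

A familiar example of a triangle building, meaning a locally finite
thick building of type $\At$, is the one belonging to $\PGL_3(\Q_2)$.
Allcock and Kato \cite{AK} proved that every lattice $\G$ in this
group has covolume at least $1/21$.  They avoid the arithmeticity
theorem by working directly with the formula
\begin{equation*}
\covol\G=\sum_x\frac{1}{|\G_x|},
\end{equation*}
where $x$ runs over representatives of the orbits of vertices.  A
small covolume makes every stabilizer large.  They study a large
stabilizer through its action on the projective plane formed by the
neighbors of its vertex, and find that it restricts the stabilizers of
those neighbors.  Matrices are needed to control the elements that act
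trivially on this plane.

Many triangle buildings are exotic: they do not come from a matrix
group, and their planes need not be Desarguesian
\cite{CMSZ,Radu-Hughes,Radu}.  But the sum makes sense for all of
them.  A \emph{lattice} on a triangle building $X$ will mean a
subgroup of $\Aut X$ with finite vertex stabilizers for which the sum
converges.  It is natural to ask whether such lattices can be
arbitrarily dense, once one fixes the \emph{order} $q$ of the
building, which is the common order of its planes.

We show that they cannot.  Every lattice on every triangle building
has a vertex $x$ such that only the identity fixes all the vertices
within distance $500$ of~$x$ (theorem~\ref{thm-radius}).  The radius
does not depend even on~$q$.  It follows (theorem~\ref{thm-covolume})
that
$$
\covol\G\ \geq\ q^{-1002(5+\log_2\log_2q)}.
$$
We make no assumption of linearity, cocompactness or transitivity.

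Three consequences appear in section~\ref{sec-finiteness}.  A finite
complex whose links are projective planes of order $q$ has a bounded
number of automorphisms per vertex.  For given $q$ and $k$ there are
only finitely many lattices with at most $k$ orbits of vertices, on
all buildings of order $q$ taken together.  And only finitely many
exotic triangle buildings of each order are panel-transitive.  Our
constants are far from sharp, we do not identify the densest lattices,
and we do not treat the types $\tilde{C}_2$ and $\tilde{G}_2$.

Like Allcock and Kato, we work directly with the covolume formula.  In
place of matrices we use the law of sines in the projective plane at
infinity.  And we compare the stabilizers of vertices a few hundred
steps apart, using the terms $1/|\G_x|$ of the covolume as
probabilities.

Lower bounds on covolume go back to Siegel \cite{Siegel} for Fuchsian
groups, and to Kazhdan and Margulis \cite{KM} for semisimple Lie
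groups.  For algebraic groups over non-archimedean fields there are
general results of Raghunathan \cite{Raghunathan}, Borel and Prasad
\cite{BP}, and Gelander and Levit \cite{GL}.  Exact minima were found
by Lubotzky \cite{Lubotzky}, Salehi Golsefidy \cite{Golsefidy} and
recently Du \cite{Du}, among others.  All of these use a linear
structure, and without one the bound can fail.  Regular trees have
infinite ascending chains of lattices \cite{BK}, and so do suitable
right-angled buildings \cite{Thomas}.  Farb, Hruska and Thomas
\cite{FHT} put covolumes and such chains on their list of problems
about lattices on polyhedral complexes.  Our theorem settles the
existence of a lower bound, and of chains, for triangle buildings.

For graphs, bounds on stabilizers are the subject of the
Goldschmidt--Sims and Weiss conjectures, which assume primitive local
actions.  Glasner \cite{Glasner} and Caprace and Le~Boudec \cite{CLB}
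proved analogues for products, under hypotheses on the projections to
the factors.  Exotic lattices are now known to share other properties
of arithmetic ones, such as the normal subgroup theorem \cite{BFL,LW}.
But the earlier bounds on their stabilizers that we know of need
strong transitivity.  Chamber-transitive actions with classical
residues have been studied by the methods of finite group theory
\cite{Timmesfeld}.  The closest result to ours is Radu's
\cite[Theorem~A$'$]{Radu}, which concerns panel-transitive buildings.
He shows that if the level $n$ Hjelmslev planes are not all Moufang,
then the stabilizer of some vertex acts faithfully at level $6n+2$.
That radius depends on the building.

Several of our tools are borrowed.  The law of sines is due to Van
Maldeghem \cite{VM}.  Following an automorphism along the edge of a
ball that it fixes, as in lemma~\ref{lem-continuity}, is a technique
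of Van Maldeghem and Van Steen \cite{VMVS} and Radu \cite{Radu}.
Attention to the last nontrivial kernel of a stabilizer is customary
in the study of amalgams \cite{Goldschmidt}.  Our measure on segments
is a finite version of a construction of Bader, Caprace and L\'ecureux
\cite{BCL}, and its symmetry is the mass transport principle
\cite{BLPS}.  Averaging proofs of the Kazhdan--Margulis theorem for
linear groups were given in \cite{GL,GLM}.

\section{The plane at infinity and its valuation}
\label{sec-plane}

In the whole paper $X$ is a triangle building of order $q\geq2$, with
its complete system of apartments.  Distance means distance in the
$1$-skeleton.  We begin with some standard facts; see
\cite{Ronan,BCL,Radu}.

The vertices have types in $\Z/3$.  The link of a vertex $x$ of type
$i$ is the incidence graph of a projective plane $\Pi_x$ of order $q$.
Its points are the neighbors of type $i+1$ and its lines are those of
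type $i-1$.  A \emph{segment} of length $n$ is a sequence of vertices
$x_0,\dots,x_n$ in which each $x_{t+1}$ is a point of $\Pi_{x_t}$, not
incident to the line $x_{t-1}$ when $t>0$.  Segments are geodesics,
and each can be extended at either end in $q^2$ ways.  So for $n\geq1$
the number having a given vertex in a given position is
$$
\nu_n=(q^2+q+1)q^{2n-2}.
$$

The building at infinity is a projective plane $\Pi$.  Its points are
the parallel classes of segments that are infinite in the forward
direction, and its lines come in the same way from the backward
direction.  We write $\vee$ and $\wedge$ for join and meet.  Fix a
vertex $x$.  For each point or line $P$ of $\Pi$ there is a unique ray
$x=P_0,P_1,P_2,\dots$ toward~$P$.  We call $\bar{P}=P_1$ the
\emph{residue} of~$P$.  Taking residues maps $\Pi$ onto $\Pi_x$ and
preserves incidence.  If the point $P$ lies on the line $\ell$ then
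their rays bound a flat sector, in which $P_a$ and $\ell_b$ have
distance $\max(a,b)$.  Every vertex at distance $n$ from $x$ lies on
the geodesic from $P_n$ to $\ell_n$ for some such pair.

For two points, or two lines, let $v_x(P,Q)$ be the largest $n$ with
$P_n=Q_n$, or $\infty$ if $P=Q$.  We omit the subscript when $x$ is
understood.  Clearly
$$
v(P,R)\geq\min\bigl(v(P,Q),v(Q,R)\bigr).
$$
So $v\geq n$ is an equivalence relation, and we call its classes
\emph{$n$-classes}.  There are $\nu_n$ of them among the points.  The
\emph{proportion} of a set of points refers to the probability measure
giving all $n$-classes equal mass.  The same goes for lines.

The points on a line $\ell$ are the ends of a $(q+1)$-regular tree
$T_\ell$, the panel tree, and each vertex of $X$ has an image in
$T_\ell$.  For $P,Q$ on $\ell$, the number $v_x(P,Q)$ is the distance
from the image of $x$ to the geodesic joining the ends $P$ and~$Q$.
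In particular the points on $\ell$ fall into $(q+1)q^{n-1}$
$n$-classes, each of which splits into $q$ classes at the next level.
Dually, the lines through a point $P$ are the ends of a tree $T_P$.

Here is the law of sines \cite{VM}.  Everything else depends on it, so
we include a proof.

\begin{lemma}
\label{lem-sines}
Let $Q$ be a point and $\ell$ a line of $\Pi$.  Then
\begin{equation}
\label{eq-sines}
v(Q,\ell):=v(Q,P)+v(Q\vee P,\ell)
\end{equation}
does not depend on the choice of the point $P\neq Q$ on $\ell$.
\end{lemma}

\begin{proof}
If $Q$ lies on $\ell$ then the sum is always infinite, so suppose it
does not.  Two choices of $P$ form a triangle with $Q$.  This triangle
is the boundary of an apartment, and both sums vanish when $x$ lies in
that apartment.  Since $X$ is connected, it is enough to replace $x$
by a point $p$ of $\Pi_x$ and check that the change in the sum is
independent of~$P$.

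Let $\e$ take the value $1$ on the points with residue $p$ and on the
lines whose residue contains $p$, and the value $0$ elsewhere.  Put
$m=Q\vee P$.  Consider an apartment containing the edge $xp$ and
having the flag $(P,m)$ at infinity.  In it one sees that the image of
$x$ in $T_m$ does not move if $\e(m)=0$.  Otherwise it crosses one
edge, and it moves toward the end $P$ exactly when $\e(P)=1$.  The
same holds with $Q$ for $P$.  So $v(Q,P)$ changes by
$\e(m)-\e(P)-\e(Q)$.

In the same way, the image of $x$ in $T_P$ does not move if $\e(P)=1$.
Otherwise it crosses one edge, toward the end $m$ exactly when
$\e(m)=1$ and toward the end $\ell$ exactly when $\e(\ell)=1$.  So
$v(m,\ell)$ changes by $1+\e(P)-\e(m)-\e(\ell)$.  The total change is
$1-\e(Q)-\e(\ell)$.
\end{proof}

By choosing $P$ so that one term of \eqref{eq-sines} vanishes, we get
\begin{equation}
\label{eq-max}
v(Q,\ell)=\max_{P\in\ell}v(Q,P)=\max_{m\ni Q}v(m,\ell).
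\end{equation}
Thus $v(Q,\ell)$ is a self-dual notion.  We will use \eqref{eq-sines}
and \eqref{eq-max} constantly.

\begin{lemma}
\label{lem-join}
If $P\neq P'$ are points with $v(P,\ell)\geq n$ and $v(P',\ell)\geq
n$, then $v(P\vee P',\ell)\geq n-v(P,P')$.  The dual statement also
holds.
\end{lemma}

\begin{proof}
We may suppose that $m=P\vee P'$ differs from $\ell$.  Put
$S=m\wedge\ell$.  One of the two points, say $P$, has $v(P,S)\leq
v(P,P')$.  Now use $v(P,\ell)=v(P,S)+v(m,\ell)$.
\end{proof}

\section{Automorphisms that fix a ball}
\label{sec-ball}

In this section $u$ is a type-preserving automorphism of $X$ fixing
$x$, so it preserves $v=v_x$.  Its \emph{depth} at $x$ is the largest
$r$ such that $u$ fixes every vertex within distance $r$ of~$x$.  This
is finite unless $u=1$.

The depth equals the minimum of $v(P,uP)$ over all points $P$, and
also the minimum of $v(\ell,u\ell)$ over all lines.  Indeed, every
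line joins two points with distinct residues, so lemma~\ref{lem-join}
and its dual show that the two minima agree.  And if $u$ fixes $P_n$
and $\ell_n$ then it fixes the geodesic between them.

Our first lemma says that in most directions $u$ fixes little more
than its depth requires.  Its analogue for trees is false.

\begin{lemma}
\label{lem-few}
Suppose $u\neq1$ has depth $r$, and let $k\geq1$.  The proportion of
points $P$ with $v(P,uP)\geq r+2k-1$ is less than $2q^{-k}$.  When
$k=1$ it is at most $5/7$.  The same holds for lines.
\end{lemma}

\begin{proof}
Put $n=r+2k-1$ and let $\Phi$ be the set of points in question.  It is
a union of $n$-classes.  Choose a point $Q$ with $v(Q,uQ)=r$ and put
$\ell_0=Q\vee uQ$.

Suppose a line $\ell$ through $Q$ contains points $P,P'$ of $\Phi$
with $v(P,P')<k$.  Applying lemma~\ref{lem-join} to $uP$ and $uP'$
gives $v(u\ell,\ell)\geq r+k$.  Hence $v(uQ,\ell)\geq r+k$, and
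\eqref{eq-sines} gives $v(\ell_0,\ell)\geq k$.  So every line through
$Q$ outside the $k$-class of $\ell_0$ meets $\Phi$ within a single
$k$-class.

Choose one line from each of the $(q+1)q^{n-1}$ $n$-classes of lines
through~$Q$.  By \eqref{eq-max}, every $n$-class of points meets a
chosen line.  Exactly $q^{n-k}$ of the chosen lines lie in the
$k$-class of $\ell_0$, and each of these meets $(q+1)q^{n-1}$
$n$-classes of points.  Each of the others meets at most $q^{n-k}$
$n$-classes in $\Phi$.  Adding up and dividing by $\nu_n$ bounds the
proportion of $\Phi$ by
$$
\frac{2(q+1)q^{1-k}-q^{2-2k}}{q^2+q+1}<2q^{-k}.
$$
For $k=1$ the left side is $(2q+1)/(q^2+q+1)\leq5/7$.
\end{proof}

An automorphism of large depth moves the points of $\Pi$ very
slightly, and $P\vee uP$ records the direction in which it moves~$P$.
The next lemma says that this direction varies continuously.  What
matters is that the modulus of continuity does not depend on the
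depth.

\begin{lemma}
\label{lem-continuity}
Suppose $u$ has depth at least $r$.  Let $j\geq1$ and let $P,P'$ be
points with $v(P,P')\geq2j$.
\begin{enumerate}
\item
\label{item-size}
If $v(P,uP)\geq r+j$ then $v(P',uP')\geq r+j$.
\item
\label{item-direction}
If $v(P,uP)=r$ then $v(P',uP')=r$ and
$v(P\vee uP,\,P'\vee uP')\geq j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a flag $(S,\ell)$ \emph{good} if $v(uS,\ell)\geq r+j$.  We claim
that two kinds of move preserve goodness.

A \emph{turn} replaces $\ell$ by a line through $S$ in the same
$j$-class.  If $uS=S$ then every flag at $S$ is good.  Otherwise
$$
v(uS,\ell)=v(S,uS)+v(S\vee uS,\ell).
$$
The first term is at least $r$.  The second is either unchanged by the
turn, or at least $j$ both before and after it.  So turns preserve
goodness.

A \emph{slide} replaces $S$ by a point of $\ell$ in the same
$j$-class.  If $u\ell=\ell$ then every flag on $\ell$ is good.
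Otherwise
$$
v(uS,\ell)=v(u\ell,\ell)+v(uS,\ell\wedge u\ell),
$$
and the same reasoning applies.

Now let $(P,\ell)$ and $(P',\ell')$ be flags with $v(\ell,\ell')\geq
j$.  Choose $S$ on $\ell$ with $v(S,P)=j$, and put $m=S\vee P'$.  Then
$v(S,P')=j$ and $v(P',\ell)\geq2j$, so $v(m,\ell)\geq j$ by
\eqref{eq-sines}.  Therefore
$$
(P,\ell),\quad(S,\ell),\quad(S,m),\quad(P',m),\quad(P',\ell')
$$
is a sequence of slides and turns.  So if $(P,\ell)$ is good then
$(P',\ell')$ is too.  By \eqref{eq-max}, either of $\ell$ and $\ell'$
may be prescribed and the other then found.

In \eqref{item-size}, every flag at $P$ is good, so every flag at $P'$
is good.  If $uP'\neq P'$, take $\ell'$ through $P'$ with residue
different from that of $P'\vee uP'$.  Then
$v(P',uP')=v(uP',\ell')\geq r+j$.

The first claim of \eqref{item-direction} is \eqref{item-size} with
$j=1$ and the two points exchanged.  For the second, take $\ell=P\vee
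uP$.  Then $(P,\ell)$ is good, so $(P',\ell')$ is good for some
$\ell'$ in the $j$-class of $\ell$.  By \eqref{eq-sines} this means
$v(P'\vee uP',\ell')\geq j$.
\end{proof}

The last lemma of this section is used only to convert a radius into a
bound on the order of a stabilizer.

\begin{lemma}
\label{lem-base}
There are points $R_1,\dots,R_b$, with $b\leq5+\log_2\log_2q$, such
that the depth of every $u$ equals $\min_iv(R_i,uR_i)$.
\end{lemma}

\begin{proof}
A quadrangle in $\Pi_x$ generates a subplane of order at least~$2$.
By Bruck's theorem \cite[Theorem~3.7]{HP}, adjoining a point outside a
subplane at least squares its order.  So $\Pi_x$ is generated by at
most $4+\log_2\log_2q$ points.  Lift them to points
$R_1,\dots,R_{b-1}$ of $\Pi$, and choose $R_b$ with $v(R_1,R_b)=1$.

Let $u\neq1$ have depth $r$.  Call a point or line $P$ \emph{steady}
if $v(P,uP)>r$.  Supposing that all the $R_i$ are steady, we will show
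that every point is, which is a contradiction.  By
lemma~\ref{lem-join}, joins and meets of steady elements with distinct
residues are steady.  So every element of $\Pi_x$ is the residue of a
steady element.  Moreover, if $P$ is a steady point then every line of
$\Pi_x$ through $\bar{P}$ is the residue of a steady line through~$P$.
By lemma~\ref{lem-continuity}\eqref{item-size}, the steady points form
a union of $2$-classes.

First we claim that if $P,P'$ are steady and $v(P,P')=1$, then their
whole $1$-class is steady.  Let $S$ lie in this class, with $v(S,P\vee
P')=1$.  By \eqref{eq-sines}, the lines $S\vee P$ and $S\vee P'$ have
distinct residues.  Take steady lines $\ell\ni P$ and $\ell'\ni P'$
with these residues.  Then $v(S,\ell)$ and $v(S,\ell')$ are at
least~$2$.  By lemma~\ref{lem-join}, $S$ is in the $2$-class of the
steady point $\ell\wedge\ell'$, so it is steady.  Any remaining point
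of the $1$-class either lies in the $2$-class of $P$, or is covered by
the same argument after replacing $P'$ by such an~$S$.  This proves
the claim.  In particular the $1$-class of $P=R_1$ is steady.

Now let $S$ be a steady point in any other $1$-class.  Choose a steady
point $O$ whose residue is a third point of $\bar{P}\vee\bar{S}$, and
put $m=O\vee P$.  Choose $P'$ in the $1$-class of $P$ with
$v(P',m)=1$, and put $m'=O\vee P'$.  These lines are steady, and
$v(m,m')=1$.  Take a steady line $\ell$ through $S$ with
$\bar\ell\neq\bar{m}$.  The points $\ell\wedge m$ and $\ell\wedge m'$
are steady and have residue $\bar{S}$.  Computing $v(\ell\wedge m',m)$
by \eqref{eq-sines} in two ways gives $v(\ell\wedge m,\ell\wedge
m')=1$.  So the claim applies to the $1$-class of~$S$.
\end{proof}

\section{Finite stabilizers along a segment}
\label{sec-stabilizers}

Now let $\G$ be a group of type-preserving automorphisms of $X$ with
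finite vertex stabilizers.  We write $K_r(x)$ for the subgroup of
$\G_x$ consisting of the elements of depth at least~$r$.  If $y$ lies
within distance $t\leq r$ of $x$, then $K_r(x)\subseteq K_{r-t}(y)$.
The goal of this section is to show how the stabilizer of $y$
restricts that of~$x$.  Finiteness enters through the following lemma.

\begin{lemma}
\label{lem-small-class}
If $K_1(y)\neq1$, then it contains an element $z\neq1$ whose
centralizer in $K_2(y)$ has index at most $q^2$.
\end{lemma}

\begin{proof}
Since $\G_y$ is finite, there is a largest $r\geq1$ for which
$V=K_r(y)$ is nontrivial.  For each point $P$ of $\Pi$ let
$$
V_P=\{z\in V\mid v_y(P,zP)>r\}.
$$
The group $V$ permutes the $q^2$ $(r+1)$-classes inside the $r$-class
of $P$, and $V_P$ is the stabilizer of one of them.  So it has index
at most $q^2$.  The intersection of all the $V_P$ is $K_{r+1}(y)=1$.
If $w\in K_2(y)$ then $wV_Pw^{-1}=V_{wP}$, and this equals $V_P$ by
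lemma~\ref{lem-continuity}\eqref{item-size}.

Let $V'$ be minimal among the nontrivial groups obtained by
intersecting $V$ with some, or none, of the $V_P$.  It is normalized
by $K_2(y)$.  Some $V_P$ does not contain it, and therefore meets it
trivially.  So $|V'|\leq q^2$, and any $z\neq1$ in $V'$ will do.
\end{proof}

Suppose $y$ lies near the edge of a large ball fixed by $w$.  Seen
from $y$, the automorphism $w$ resembles an elation, whose axis points
back to the center of the ball.  If $w$ commutes with $z$ then it
preserves the directions in which $z$ moves points.  These two
properties are in conflict when $z$ moves the axis as much as it can.

\begin{lemma}
\label{lem-commuting}
Let $j\geq3$, let $x_0,\dots,x_{3j-2}$ be a segment, and put $x=x_0$
and $y=x_{2j-2}$.  Let $z\neq1$ fix $y$, with depth $r$ there.
Suppose $\Pi$ has a line $A$ with $v_y(A,zA)=r$ whose ray from $y$
passes through~$x$.  Then every $w\in K_{2j}(x)$ that commutes with
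$z$ fixes $x_{3j-2}$.
\end{lemma}

\begin{proof}
Until the last paragraph, valuations and residues are taken at~$y$.
For a point $P$ on $A$ we have
$$
v(zP,A)=v(zP,A\wedge zA)+r.
$$
The points on a line have $q+1\geq3$ residues.  So we can choose
points $P$ and $P'$ on $A$, with distinct residues, such that
$v(zP,A)=v(zP',A)=r$.  Put $m=P\vee zP$ and $m'=P'\vee zP'$.  Since
$$
r=v(zP,A)=v(P,zP)+v(m,A)
$$
and $z$ has depth $r$, we get $v(P,zP)=r$ and $\bar{m}\neq\bar{A}$.
The same holds for $P'$ and $m'$.  So $\bar{m}$, $\bar{m}'$ and
$\bar{A}$ are the sides of a triangle in $\Pi_y$, and the residue of
$Q=m\wedge m'$ does not lie on $\bar{A}$.

We have $x=A_{2j-2}$.  Because $P$ lies on $A$, the vertex $P_{2j}$ is
at distance $2j$ from $x$, so $w$ fixes it.  That is,
$v(P,wP)\geq2j$.  As $w$ commutes with $z$, we have $wm=wP\vee z(wP)$.
Lemma~\ref{lem-continuity}\eqref{item-direction}, applied to $z$, now
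gives $v(m,wm)\geq j$.  Likewise $v(m',wm')\geq j$.  So $v(wQ,m)$ and
$v(wQ,m')$ are at least $j$, and the dual of lemma~\ref{lem-join}
gives $v(Q,wQ)\geq j$.

Since $\bar{Q}$ does not lie on $\bar{A}$, the segment from $x$ to $y$
followed by the ray from $y$ to $Q$ is the ray from $x$ to~$Q$.
Therefore
$$
v_x(Q,wQ)\geq(2j-2)+j=2j+(j-2).
$$
Let $Q'$ be a point whose ray from $x$ begins with the given segment.
Then $v_x(Q,Q')\geq2j-2>2(j-2)$.  Apply
lemma~\ref{lem-continuity}\eqref{item-size} to $w$ at $x$, with $2j$
and $j-2$ in place of $r$ and~$j$.  It gives $v_x(Q',wQ')\geq3j-2$, as
required.
\end{proof}

\section{The covolume bound}
\label{sec-covolume}

In the next two lemmas $\G$ is a type-preserving lattice.  The
\emph{share} of a $\G$-invariant set of vertices means the sum of
$1/|\G_x|$ over its orbits, divided by $\covol\G$.  For a
$\G$-invariant set $E$ of segments of length $n$, we define
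$$
\Pr(E)=\frac{1}{\nu_n\covol\G}\sum_{\sigma\in\G\backslash E}
\frac{1}{|\G_\sigma|}.
$$
Fix any position $t$ with $0\leq t\leq n$.  Grouping the terms by the
orbit of $x_t$ and using the orbit-stabilizer theorem gives
$$
\Pr(E)=\sum_x\frac{1}{|\G_x|\covol\G}\cdot
\frac{\#\{\sigma\in E\mid x_t=x\}}{\nu_n}.
$$
So $\Pr$ is a probability measure, and the orbit of each $x_t$ is
distributed according to its share.  Given $x_t$, the part of the
segment after it is uniformly distributed, and so is the part before
it.  We may therefore apply lemma~\ref{lem-few} from any vertex of a
random segment, looking in either direction.

Call a vertex $x$ \emph{thin} if $K_{500}(x)\neq1$.  A thin vertex is
\emph{slow} if
$$
[K_{352}(x):K_{500}(x)]\leq q^9,
$$
and \emph{fast} otherwise.  We bound the shares of the two kinds
separately.

\begin{lemma}
\label{lem-slow}
The slow vertices have share at most $\frac15+\frac1{32}$.
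\end{lemma}

\begin{proof}
Take a random segment of length $148$, and let $x$ and $x'$ be its
vertices in two specified positions at least $37$ apart.  Say that a
nontrivial element of $K_{352}(x)$ \emph{persists to $x'$} if it fixes
$x'$ and its depth there is at least its depth $r$ at~$x$.  In that
case it fixes the first $r+37$ steps of every ray from $x$ through
$x'$.  Given $x$ and the element, this has probability less than
$2q^{-19}$ by lemma~\ref{lem-few}.  So the expected fraction of
$K_{352}(x)$ that persists is less than $2q^{-19}$.  By Markov's
inequality, the fraction reaches $\frac14q^{-9}$ with probability at
most $8q^{-10}$.  The same is true with $x$ and $x'$ exchanged.

Suppose $x$ and $x'$ are both slow, and put $G=K_{352}(x)\cap
K_{352}(x')$.  The two vertices are within distance $148$, so $G$
contains $K_{500}(x)$ and $K_{500}(x')$.  Hence it is nontrivial, and
has index at most $q^9$ in both $K_{352}(x)$ and $K_{352}(x')$.  Each
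nontrivial element of $G$ persists from one of the two vertices to the
other, according to which of its two depths is smaller.  These
elements make up at least half of $G$.  So for one of the vertices,
the fraction that persists is at least $\frac14q^{-9}$.  It follows
that $x$ and $x'$ are both slow with probability at most
$16q^{-10}\leq1/64$.

Apply this to the ten pairs among $x_0,x_{37},x_{74},x_{111},x_{148}$.
If $s$ is the share of the slow vertices, then inclusion-exclusion
gives $5s-10/64\leq1$.
\end{proof}

\begin{lemma}
\label{lem-fast}
The fast vertices have share at most $\frac57+\frac1{64}$.
\end{lemma}

\begin{proof}
Take a random segment of length $526$, and put $x=x_0$ and
$y=x_{350}$.  This is the situation of lemma~\ref{lem-commuting} with
$j=176$.  Call the segment \emph{transverse} if there exist $z$ and
$A$ as in that lemma, with $z\in\G_y$, such that the centralizer of
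$z$ in $K_2(y)$ has index at most $q^2$.  This is a $\G$-invariant
condition.

First we condition on $y$.  If $K_1(y)\neq1$, choose $z$ by
lemma~\ref{lem-small-class}.  By lemma~\ref{lem-few}, at least $2/7$
of all lines $A$ have $v_y(A,zA)$ equal to the depth of~$z$.  So at
least $2/7$ of the choices for $x$ lie on the ray toward such a line.
If $x$ is fast then $K_1(y)\neq1$, because $K_{352}(x)\subseteq
K_2(y)$.  Therefore
$$
\Pr(\hbox{$x$ is fast and the segment is not transverse})\leq5/7.
$$

Next we condition on $x$, assumed fast.  Let $f$ be the fraction of
$K_{352}(x)$ that fixes $x_{526}$.  The elements of depth at least
$500$ make up less than $q^{-9}$ of this group.  Every other element
has depth at most $526-27$, so by lemma~\ref{lem-few} it fixes
$x_{526}$ with probability less than $2q^{-14}$.  Hence $f$ has
expectation at most $q^{-9}+2q^{-14}\leq2q^{-9}$.

On the other hand, suppose the segment is transverse.  The centralizer
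of $z$ in $K_{352}(x)$ has index at most $q^2$, and it fixes $x_{526}$
by lemma~\ref{lem-commuting}.  So $f\geq q^{-2}$.  Markov's inequality
gives
$$
\Pr(\hbox{$x$ is fast and the segment is transverse})
\leq2q^{-7}\leq1/64.
$$
Adding the two estimates completes the proof.
\end{proof}

We can now prove the main results.  From here on lattices need not
preserve types.

\begin{theorem}
\label{thm-radius}
Let $\G$ be a lattice on a triangle building.  Then there is a vertex
$x$ such that only the identity of $\G$ fixes every vertex within
distance $500$ of~$x$.  Indeed, such vertices account for more than
$1/30$ of the covolume.
\end{theorem}

\begin{proof}
The type-preserving elements of $\G$ form a subgroup of finite index,
which contains every element that fixes a triangle pointwise.  Passing
to it changes neither the set of vertices in question nor its share.
By lemmas \ref{lem-slow} and~\ref{lem-fast}, the thin vertices have
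share at most
$$
\frac15+\frac1{32}+\frac57+\frac1{64}<\frac{29}{30}.
$$
The vertices that are not thin are the ones we want.
\end{proof}

\begin{theorem}
\label{thm-covolume}
Put $C(q)=q^{1002(5+\log_2\log_2q)}$.  Every lattice $\G$ on a
triangle building of order $q$ has a vertex stabilizer of order at
most $C(q)$.  In particular $\covol\G\geq1/C(q)$.
\end{theorem}

\begin{proof}
Take $x$ from theorem~\ref{thm-radius} and $R_1,\dots,R_b$ from
lemma~\ref{lem-base}.  A type-preserving element of $\G_x$ that fixes
the $500$-class of every $R_i$ has depth at least $500$, so it is
trivial.  The type-preserving elements have index at most $2$ in
$\G_x$, and $\nu_{500}<q^{1001}$.  So
$|\G_x|\leq2\nu_{500}^{\,b}\leq q^{1002b}$.
\end{proof}

\begin{remarks}
A finite Desarguesian plane is generated by five points.  So if all
the links are Desarguesian then one may take $b\leq6$, and the lower
bound becomes a fixed power of~$q$.  Some power of $q$ must be lost,
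because $\PGL_3(\F_q[t])$ has covolume
$3/\bigl((q-1)(q^2-1)^2(q^3-1)\bigr)$ by the mass formula for vector
bundles on the projective line.  For the building of $\PGL_3$ over a
local field or skew field, the theorem applies to lattices in the full
automorphism group of the building.
\end{remarks}

\section{Finiteness}
\label{sec-finiteness}

Passing to a larger lattice divides the covolume by the index.  So
theorem~\ref{thm-covolume} has the following immediate consequence.

\begin{corollary}
\label{cor-chains}
No triangle building has an infinite strictly ascending chain of
lattices.  Every lattice on it lies in a maximal one.\qed
\end{corollary}

The next statement is an analogue of Hurwitz's bound for Riemann
surfaces.  By a \emph{triangle complex} of order $q$ we mean a
connected $2$-dimensional simplicial complex in which every vertex
link is the incidence graph of a projective plane of order~$q$.  Its
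universal cover is a triangle building \cite[Theorem~7.3]{CL}.

\begin{corollary}
\label{cor-Hurwitz}
A finite triangle complex $Y$ of order $q$ with $N$ vertices has at
most $C(q)N$ automorphisms.  If $\Aut Y$ is transitive on vertices,
then an automorphism fixing a ball of radius $500$ pointwise is
trivial.
\end{corollary}

\begin{proof}
The lifts of the automorphisms to the universal cover form a group
$\G$.  Its vertex stabilizers map isomorphically to those of $\Aut Y$,
so it is a lattice of covolume $N/|\Aut Y|$.  This proves the first
claim.  An automorphism that fixes a ball of $Y$ pointwise has a lift
that fixes a ball of the same radius.  In the transitive case, every
vertex has the property in theorem~\ref{thm-radius}, so this lift is
trivial.
\end{proof}

Finally we give an analogue of the Goldschmidt--Sims finiteness
statement.  It needs no hypothesis on the local actions.

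\begin{theorem}
\label{thm-finiteness}
Fix $q$ and $k$.  Up to isomorphism, there are only finitely many
pairs $(X,\G)$ in which $X$ is a triangle building of order $q$ and
$\G$ is a lattice on it with at most $k$ orbits of vertices.
\end{theorem}

\begin{proof}
By theorem~\ref{thm-covolume} and the connectedness of $X$, every
vertex $y$ lies within distance $k$ of a vertex $x$ with $|\G_x|\leq
C(q)$.  The index of $\G_x\cap\G_y$ in $\G_y$ is at most the size of a
ball of radius~$k$.  So all stabilizers have order bounded in terms of
$q$ and~$k$, and the number of orbits of simplices is bounded too.
Hence the action on the barycentric subdivision of $X$ gives one of
finitely many complexes of groups.  Since $X$ is simply connected, the
complex of groups determines the pair $(X,\G)$
\cite[Chapter~III.$\mathcal{C}$]{BH}.
\end{proof}

\begin{corollary}
\label{cor-panel-transitive}
For each $q$ there are only finitely many exotic triangle buildings of
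order $q$ whose type-preserving automorphism group is transitive on
the edges of each type.
\end{corollary}

\begin{proof}
Radu \cite[Theorem~A]{Radu} proved that the automorphism group of such
a building is discrete, that is, has finite vertex stabilizers.  It
has at most three orbits of vertices, so
theorem~\ref{thm-finiteness} applies.
\end{proof}

\end{document}
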